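\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\title{Normal Subgroups of Finite Type in the Mapping Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\Para[1]{\smallskip\noindent{\bf #1: }}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\cd}{cd}
\newcommand\FP{\mathrm{FP}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\Torelli{\mathcal{I}}
\newcommand\Teich{\mathcal{T}}

\begin{document}
\maketitle

\begin{abstract}
The Torelli group is known not to have a finite classifying space. We show that this is
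one instance of a general rigidity theorem: on a closed surface of genus $g\geq 2$, every
normal subgroup of the mapping class group of type $\FP_\infty$ is finite or has finite
index. It is enough to assume type $\FP_{4g-5}$. Thus, apart from Teichm\"uller space and
the finite covers, no manifold that regularly covers the moduli space of curves has the
homotopy type of a finite complex. The proof combines a cut-and-paste induction with Smith
theory for involutions. Along the way we prove the same theorem for punctured spheres.
\end{abstract}

\section{Introduction}
Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$. Its {\em mapping class group}
$\Mod(\Sigma_g)$ acts properly on Teichm\"uller space $\Teich_g$, and the normal subgroups of
$\Mod(\Sigma_g)$ correspond to the regular covers of the moduli space $\Teich_g/\Mod(\Sigma_g)$.
We ask which of these subgroups are of finite type. A group $G$ is of {\em type $\FP_n$} over a
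ring $R$ if the trivial $RG$-module $R$ has a projective resolution that is finitely generated in
degrees at most $n$. A group with a classifying space with finite $n$-skeleton is of type $\FP_n$
over $\Z$, and hence over every field.

Finite subgroups and finite-index subgroups of $\Mod(\Sigma_g)$ are of type $\FP_\infty$. The
most studied normal subgroup of any other kind is the {\em Torelli group} $\Torelli(\Sigma_g)$,
the kernel of the action on $H_1(\Sigma_g;\Z)$. It has a good deal of finiteness. It is finitely
generated for $g\geq 3$ \cite{J}, and its homology is finitely generated in degrees at most $g-2$
\cite{Ga2}. In large genus the terms of its Johnson filtration are finitely generated as well
\cite{EH,CEP}. However, $\Torelli(\Sigma_g)$ is not of type $\FP_\infty$ \cite{Me,Ak,BBM}.

Once the surface has a puncture, there is an infinite normal subgroup of infinite index with a
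finite classifying space. It is the kernel in the Birman exact sequence
$$1\longrightarrow\pi_1(\Sigma_g)\longrightarrow\Mod(\Sigma_g\setminus\{x\})\longrightarrow\Mod(\Sigma_g)\longrightarrow 1.$$
Our main theorem says that a closed surface has no such subgroup.

\begin{theorem}\label{theorem:main}
Let $g\geq 2$, and let $N$ be a normal subgroup of $\Mod(\Sigma_g)$ of type $\FP_{4g-5}$ over
$\F_2$. Then $N$ is finite or has finite index.
\end{theorem}

Nothing is assumed about the elements of $N$ or about the quotient by $N$. In particular, the
theorem applies to the kernel of every representation whose image and kernel are both infinite.
In terms of moduli space it says the following.

\begin{corollary}\label{corollary:covers}
Let $N$ be a nontrivial torsion-free normal subgroup of $\Mod(\Sigma_g)$ of infinite index. Then
the manifold $\Teich_g/N$ is not homotopy equivalent to a complex with finite $(4g-5)$-skeleton.
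\end{corollary}

Inside the Torelli group the degree improves. Let $\mathcal{K}(\Sigma_g)$ be the {\em Johnson
kernel}, the subgroup generated by twists about separating curves.

\begin{corollary}\label{corollary:torelli}
Let $N\neq 1$ be a subgroup of $\Torelli(\Sigma_g)$ that is normal in $\Mod(\Sigma_g)$. Then $N$ is
not of type $\FP_{3g-5}$. If $N\subset\mathcal{K}(\Sigma_g)$, then $N$ is not of type $\FP_{2g-3}$.
\end{corollary}

\noindent
This covers every nontrivial characteristic subgroup of the Torelli group, for instance each
term of its lower central series and of its derived series.

Two steps in the proof of Theorem \ref{theorem:main} are of independent interest. The first concerns
the sphere $S_0^m$ with $m$ punctures, whose mapping classes are allowed to permute the punctures.

\begin{theorem}\label{theorem:sphere}
Let $m\geq 4$, and let $N$ be a normal subgroup of $\Mod(S_0^m)$ of type $\FP_{m-3}$ over $\F_2$.
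Then $N$ is finite or has finite index.
\end{theorem}

\noindent
The second gives a better degree for subgroups that contain powers of twists.

\begin{theorem}\label{theorem:twist}
Let $N$ be a normal subgroup of $\Mod(\Sigma_g)$ that contains a nontrivial power of a Dehn twist
about a nonseparating curve. If $N$ is of type $\FP_{3g-3}$ over $\F_2$, then $N$ has finite index.
\end{theorem}

\noindent
Theorem \ref{theorem:twist} applies to the kernels of the projective $SO(3)$ and $SU(2)$ quantum
representations whenever their images are infinite, as they are for all but finitely many
levels \cite{Fu}.

We now describe the proof of Theorem \ref{theorem:main}. Putman \cite{P} developed the machinery
for studying the Torelli group by restricting it to subsurfaces and inducting. We would like to
do the same with an arbitrary normal subgroup $N$, but there is no reason for a restriction of $N$ to
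inherit its finiteness properties. What does inherit them, over $\F_2$, is the centralizer in $N$ of
an involution $\tau$. This centralizer is a normal subgroup of a mapping class group of
$\Sigma_g/\tau$. We therefore cut the quotient surface, rather than $\Sigma_g$. A dimension count
produces an element of $N$ supported over one of the pieces. We then paste in a new involution
away from that piece, and it has a quotient of smaller genus. The induction ends at a hyperelliptic
involution. There Theorem \ref{theorem:sphere} shows that $N$ contains a power of a twist, and Theorem
\ref{theorem:twist} finishes the proof.

\Para{History and Comments}
The earlier results in this direction that we know of each concern a particular family of subgroups. Mess \cite{Me} showed
that $\Torelli(\Sigma_2)$ is free of infinite rank. Akita \cite{Ak} showed that the Torelli group
and the Johnson kernel have infinite-dimensional rational homology in large genus.
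Bestvina--Bux--Margalit \cite{BBM} and Gaifullin \cite{Ga1} showed that $H_i(\Torelli(\Sigma_g))$ is
infinitely generated for $2g-3\leq i\leq 3g-5$. Church--Farb \cite{CF} showed that the kernel of the
Magnus representation, on a surface with boundary, is not finitely generated. Dahmani \cite{Da} and
Clay--Mangahas--Margalit \cite{CMM} gave infinite presentations for the normal closures of various
large powers. We know of no earlier theorem that applies to all normal subgroups.

Theorem \ref{theorem:main} has two limitations. First, it does not find the first degree in which
finiteness fails. For the Torelli group itself the degree $2g-3$ of \cite{Ga1} is better than ours,
and we do not narrow the gap between that result and the positive results of \cite{Ga2,Ga3}. Second,
$N$ must be normal in the whole mapping class group. In genus $2$ this is necessary. The level $2$
subgroup of $\Mod(\Sigma_2)$ maps onto the pure mapping class group of $S_0^6$ with finite kernel, so it has a
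virtually free Birman kernel as a normal subgroup. For $g\geq 3$ we do not know whether the theorem
holds in every finite-index subgroup.

Several of our tools are borrowed. Lemma \ref{lemma:dimension} is due to Fel'dman \cite{Fe} and
Bieri \cite{Bi}. Lemma \ref{lemma:smith} is a case of a theorem of Hamilton \cite{Ham}, which builds
on Brown's work on Farrell cohomology \cite{Br}. We include short proofs of both. Using
commutators to shrink the support of an element of a normal subgroup is standard \cite{Iv}. The
cohomology class in Section \ref{section:twist} comes from a geometric cycle in the sense of
Millson--Raghunathan \cite{MR}.

\Para{Outline and Conventions}
Section \ref{section:prelim} contains preliminaries. In Section \ref{section:meet} we show that a
normal subgroup of finite type meets every sufficiently large stabilizer. Section
\ref{section:sphere} proves Theorem \ref{theorem:sphere}, and Section \ref{section:descent} carries out
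the induction on involutions. Section \ref{section:twist} proves Theorem \ref{theorem:twist} and then
the main theorem. An appendix contains two auxiliary lemmas.

Throughout, $k=\F_2$. Cohomological dimension and finiteness properties are taken over $k$. A group
is of {\em type $\FP$} if it is of type $\FP_\infty$ and has finite cohomological dimension. A group of
type $\FP_n$ with $\cd\leq n$ is of type $\FP$, and type $\FP_n$ is preserved on passing to
subgroups or overgroups of finite index. A {\em curve} is an isotopy class of essential, nonperipheral
simple closed curves, and $T_c$ is the Dehn twist about $c$. We refer to \cite{FM} for standard
facts about mapping class groups.

\section{Preliminaries}\label{section:prelim}

\subsection{Stabilizers of multicurves}
Let $S=S_h^m$ be a surface of genus $h$ with $m$ punctures and negative Euler characteristic. Set
$\xi(S)=3h-3+m$, and
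$$\nu(S)=\begin{cases} m-3 & \text{if } h=0,\\ 4h-4+m & \text{if } h\geq 1 \text{ and } m\geq 1,\\ 4h-5 & \text{if } m=0.\end{cases}$$
A {\em multicurve} $\sigma$ is a possibly empty set of distinct disjoint curves. Its {\em pieces} are the
components of its complement, regarded as punctured surfaces. Let $\Tw(\sigma)\cong\Z^{|\sigma|}$
be the group generated by the twists about the curves of $\sigma$. For $\Gamma\subset\Mod(S)$, let
$\Gamma_\sigma$ be the stabilizer of $\sigma$ in $\Gamma$.

\Para{Definition}
A subgroup of $\Mod(S)$ is {\em neat} if it has finite index and acts trivially on $H_1(S;\Z/3)$.

\begin{theorem}[Ivanov {\cite[Chapter 1]{Iv}}]\label{theorem:ivanov}
A neat subgroup $\Gamma$ is torsion-free. The group $\Gamma_\sigma$ preserves each curve and each
piece of $\sigma$. For each piece $W$, the restriction map $r_W\colon\Gamma_\sigma\to\Mod(W)$ has
torsion-free image. The map $\prod_W r_W$ has kernel $\Gamma\cap\Tw(\sigma)$, and its image has
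finite index in $\prod_W\Mod(W)$.
\end{theorem}

\begin{theorem}[Harer \cite{Ha}]\label{theorem:harer}
A torsion-free finite-index subgroup of $\Mod(S)$ is a duality group of dimension $\nu(S)$ whose
dualizing module is free abelian. In particular, it is of type $\FP$ and has $\cd=\nu(S)$.
\end{theorem}

\subsection{Dimensions of extensions}
\begin{lemma}\label{lemma:dimension}
Let $1\to N\to G\to Q\to 1$ be exact, with $N$ of type $\FP$ and $\cd N=n$.
\begin{itemize}
\item[(a)] If $\cd Q<\infty$, then $\cd G=n+\cd Q$.
\item[(b)] If $Q$ is finitely generated and infinite, then $\cd G>n$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $N$ is of type $\FP$, the space $D=H^n(N;kN)$ is nonzero and the cohomology of $N$ commutes with
direct sums. Hence $H^n(N;kG)$ is a direct sum of copies of $D$ that $Q$ permutes freely. It is
thus a nonzero free $kQ$-module.

For (a), let $q=\cd Q$. The Hochschild--Serre spectral sequence gives $\cd G\leq n+q$ and
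$H^{n+q}(G;E)=H^q(Q;H^n(N;E))$. As $E$ ranges over the free $kG$-modules, $H^n(N;E)$ is a free
$kQ$-module of arbitrarily large rank. Since $H^q(Q;-)$ is right exact and nonzero, it is nonzero on
some such module.

For (b), assume that $\cd G\leq n$. Let $M$ be the $kG$-module of all functions $G\to k$, and let
$M_0\subset M$ consist of the functions supported on $N$. Since $N$ is of type $\FP$,
$$H_n(N;M)=\Hom_k(H^n(N;kG),k)\quad\text{and}\quad H_n(N;M_0)=\Hom_k(D,k)\neq 0.$$
Since $Q$ is finitely generated, the $Q$-coinvariants of $H_n(N;M)$ are dual to the $Q$-invariants
of $H^n(N;kG)$. These vanish because $Q$ is infinite. So the map $H_n(N;M)\to H_n(G;M)$ is zero.

On the other hand, distinct translates of $M_0$ have disjoint supports, so $\Ind_N^GM_0$ embeds in
$M$. The functor $H_n(G;-)$ is left exact, so the map
$$H_n(N;M_0)=H_n(G;\Ind_N^GM_0)\longrightarrow H_n(G;M)$$
is injective. This map factors through $H_n(N;M)$, a contradiction.
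\end{proof}

\noindent
For a multicurve $\sigma$, set $\nu(\sigma)=|\sigma|+\sum_W\nu(W)$, where $W$ ranges over the pieces.
Theorems \ref{theorem:ivanov} and \ref{theorem:harer} and Lemma \ref{lemma:dimension}(a) give
\begin{equation}\label{eq:stabilizer}
\cd\Gamma_\sigma\geq\nu(\sigma)\quad\text{for every neat }\Gamma.
\end{equation}

\subsection{Centralizers of involutions}
By an {\em involution} of $\Sigma_g$ we mean an orientation-preserving homeomorphism $\tau$ of order
$2$ that has a fixed point. Let $s(\tau)$ be the genus of $\Sigma_g/\tau$. The number of fixed points
is $m=2g+2-4s(\tau)\geq 2$, and $\tau$ is {\em hyperelliptic} if $s(\tau)=0$. Let $S_\tau$ be
$\Sigma_g/\tau$ punctured at the branch points, and let $C(\tau)$ be the centralizer of $\tau$ in
$\Mod(\Sigma_g)$.

\begin{theorem}[Birman--Hilden \cite{BH}, Maclachlan--Harvey \cite{MH}]\label{theorem:bh}
Projection to the quotient surface identifies $C(\tau)/\langle\tau\rangle$ with a finite-index
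subgroup of $\Mod(S_\tau)$. If $\tau$ is hyperelliptic, this subgroup is all of $\Mod(S_0^{2g+2})$.
\end{theorem}

\noindent
The next lemma is the reason we work in characteristic $2$.

\begin{lemma}\label{lemma:smith}
Let $N$ be a torsion-free normal subgroup of $\Mod(\Sigma_g)$ of type $\FP$, and let $\tau$ be an
involution. Then $N\cap C(\tau)$ is of type $\FP$.
\end{lemma}
\begin{proof}
Set $C=N\cap C(\tau)$, so $\cd C<\infty$. We use the following criterion \cite[Theorem 1.3]{Bi}. A
group $G$ is of type $\FP_\infty$ if and only if $\varinjlim H^i(G;M_\alpha)=0$ for all $i$ and all
directed systems of $kG$-modules with $\varinjlim M_\alpha=0$.

The group $G=N\rtimes\langle\tau\rangle$ is of type $\FP_\infty$, and it acts on $\Teich_g$ with
stabilizers of order at most $2$. The set $X$ of points with nontrivial stabilizer is the disjoint
union of the fixed sets of the elements of order $2$. The fixed set of $\tau$ is a Teichm\"uller
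space, so it is contractible. Its stabilizer in $G$ is $C\times\langle\tau\rangle$. Since $G$ acts freely
off $X$, we have $H^j_G(\Teich_g,X;M)=0$ for $j>6g-6$ and every $kG$-module $M$. Therefore restriction
\begin{equation}\label{eq:restrict}
H^j(G;M)\longrightarrow H^j(C\times\langle\tau\rangle;M)
\end{equation}
is surjective for $j\geq 6g-6$, since its target is a direct factor of $H^j_G(X;M)$.

Now let $M_\alpha$ be a directed system of $kC$-modules with limit $0$. Let $\tau$ act trivially on
them, and let $M_\alpha'$ be the induced $kG$-modules. Then $\varinjlim H^j(G;M'_\alpha)=0$. As a
$(C\times\langle\tau\rangle)$-module, $M_\alpha$ is naturally a direct summand of $M'_\alpha$. By
\eqref{eq:restrict}, we get $\varinjlim H^j(C\times\langle\tau\rangle;M_\alpha)=0$ for all large $j$.
Since $k=\F_2$, the K\"unneth formula gives
$$H^j(C\times\langle\tau\rangle;M_\alpha)=\bigoplus_{i\leq j}H^i(C;M_\alpha),$$
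naturally in $\alpha$. Hence $\varinjlim H^i(C;M_\alpha)=0$ for all $i$.
\end{proof}

\section{Elements with small support}\label{section:meet}
In this section $\xi(S)\geq 1$ and $\Gamma$ is a neat subgroup of $\Mod(S)$. Our goal is the following.

\begin{proposition}\label{proposition:meet}
Let $N\neq 1$ be a normal subgroup of $\Gamma$ of type $\FP$, and let $\sigma$ be a multicurve with
$\nu(\sigma)\geq\nu(S)-1$. Then $N$ contains one of the following:
\begin{itemize}
\item[(i)] a nontrivial element of $\Tw(\sigma)$ with all exponents even, or
\item[(ii)] an element $T_{b'}^eT_b^{-e}$, where $e>0$ is even and $b\neq b'$ are curves in the same
piece of $\sigma$.
\end{itemize}
\end{proposition}

\noindent
Elements of the second kind arise as follows.

\begin{lemma}\label{lemma:commutator}
Let $N$ be normal in $\Gamma$, and assume that $r_W(N\cap\Gamma_\sigma)\neq 1$ for some piece $W$.
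Then $N$ contains an element as in (ii) with $b$ and $b'$ in $W$.
\end{lemma}
\begin{proof}
Choose $x\in N\cap\Gamma_\sigma$ with $r_W(x)\neq 1$. Then $r_W(x)$ has infinite order, so it takes
some curve $b$ in $W$ to a curve $b'\neq b$. Choose an even $e>0$ with $T_b^e\in\Gamma$. The element
$xT_b^ex^{-1}T_b^{-e}=T_{b'}^eT_b^{-e}$ lies in $N$.
\end{proof}

\subsection{Free normal subgroups}
The dimension count that proves Proposition \ref{proposition:meet} does not work when $N$ is free, so we
treat that case first. We use Gersten's theorem \cite{Ge}: the fixed subgroup of an automorphism of
a finitely generated free group is finitely generated.

\begin{lemma}\label{lemma:free}
Let $F\neq 1$ be a finitely generated free normal subgroup of $\Gamma$. Then $F\cap\Gamma_P\neq 1$ for
every pants decomposition $P$ of $S$.
\end{lemma}
\begin{proof}
For a multicurve $\sigma$, write $F_\sigma=F\cap\Gamma_\sigma$. This is the subgroup of $F$ fixed by
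conjugation by $\prod_{c\in\sigma}T_c^e$ for a suitable $e>0$. By Gersten's theorem it is finitely generated.

\Para{Claim}
Assume that $F_\sigma\neq 1$ and that $\sigma$ is not a pants decomposition. Then
$F_{\sigma\cup\{c\}}\neq 1$ for some curve $c$ in a piece of $\sigma$. If $|\sigma|=\xi(S)-1$, this
holds for every such curve $c$.

\Para{Proof of Claim}
If $F_\sigma\subset\Tw(\sigma)$, every $c$ works. Otherwise $F_W=r_W(F_\sigma)$ is nontrivial for some
piece $W$. It is a finitely generated normal subgroup of $\Gamma_W=r_W(\Gamma_\sigma)$, which is
torsion-free and has finite index in $\Mod(W)$. In particular, $\xi(W)\geq 1$.

Suppose that $\xi(W)=1$, which is automatic if $|\sigma|=\xi(S)-1$. Then $\Gamma_W$ is a finitely
generated free group, so its nontrivial finitely generated normal subgroup $F_W$ has finite index.
Thus $F_W$ contains a nontrivial power of $T_c$ for every curve $c$ in $W$. A preimage of this power in
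$F_\sigma$ fixes $c$, as required.

Suppose instead that $\xi(W)\geq 2$. We first check that $F_W$ is free. Lemma \ref{lemma:commutator}
gives an element $x=T_{b'}^eT_b^{-e}\in F_\sigma$ such that $r_W(x)$ has infinite order. The kernel of
$r_W|_{F_\sigma}$ fixes $b$ and $b'$, so it lies in the centralizer of $x$ in $F_\sigma$. That
centralizer is infinite cyclic and contains $x$, so $r_W$ is injective on it. The kernel is
therefore trivial, and $F_W\cong F_\sigma$.

It now suffices to find a nontrivial element of $F_W$ that fixes a curve in $W$. Let
$A\cong\Z^2$ be a subgroup of $\Gamma_W$ generated by powers of twists about two disjoint curves. If
$A\cap F_W\neq 1$, we are done. If not, apply Lemma \ref{lemma:out} from the appendix to the
conjugation map $A\to\Out(F_W)$. It gives $1\neq\alpha\in A$ and $y,z\in F_W$ with $y\neq 1$ such that
$z\alpha$ commutes with $y$. Since $z\alpha$ has infinite order modulo $F_W$, the elements $y$ and
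$z\alpha$ generate a copy of $\Z^2$. A pseudo-Anosov mapping class has virtually cyclic centralizer,
so $y$ is reducible. A nontrivial power of $y$ thus fixes a curve. This proves the claim.

\smallskip
Applying the claim repeatedly, starting from $\sigma=\emptyset$, we find one pants decomposition $P$
with $F_P\neq 1$. By the last sentence of the claim, this property persists when one curve of $P$ is
replaced by another. Any two pants decompositions are joined by a sequence of such moves \cite{Hat}.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Proposition \ref{proposition:meet}]
We first show that $N\cap\Gamma_\sigma\neq 1$. Since $N$ is nontrivial and torsion-free, $\cd N\geq 1$.
If $\cd N=1$, then $N$ is free by Dunwoody's theorem \cite{Du}, and it is finitely generated. Lemma
\ref{lemma:free}, applied to a pants decomposition containing $\sigma$, gives $N\cap\Gamma_\sigma\neq 1$.
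If $\cd N\geq 2$ and $N\cap\Gamma_\sigma=1$, then Lemma \ref{lemma:dimension}(a) and
\eqref{eq:stabilizer} give
$$\nu(S)=\cd\Gamma\geq\cd(N\rtimes\Gamma_\sigma)\geq 2+\nu(\sigma)\geq\nu(S)+1,$$
which is absurd.

If $N\cap\Gamma_\sigma\subset\Tw(\sigma)$, the square of a nontrivial element is as in (i). Otherwise
Lemma \ref{lemma:commutator} gives an element as in (ii).
\end{proof}

\section{Punctured spheres}\label{section:sphere}
\begin{proof}[Proof of Theorem \ref{theorem:sphere}]
Let $G=\Mod(S_0^m)$, and let $\Gamma=\PMod(S_0^m)$ be the subgroup fixing each puncture. The group
$\Gamma$ is torsion-free, and $\cd\Gamma=m-3$. Assume that the theorem is false. Intersecting a
counterexample with $\Gamma$, we get a nontrivial subgroup $N\subset\Gamma$ that is normal in $G$, of
infinite index, and of type $\FP$. Choose such an $N$ with $n=\cd N$ as large as possible. Set
$$Q=G/N\quad\text{and}\quad q=m-3-n<m-3.$$

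\Para{Claim 1}
Every central element of $Q$ has finite order.

\Para{Proof of Claim}
Suppose that $z$ is central and has infinite order. Passing to a power, we can assume that
$z\in\Gamma/N$. The preimage of $\langle z\rangle$ lies in $\Gamma$, is normal in $G$, and is of type
$\FP$. It has dimension $n+1$ by Lemma \ref{lemma:dimension}(a). By the choice of $N$, it has finite
index. The transfer then gives a nontrivial homomorphism $Q\to\langle z\rangle\cong\Z$. This is
impossible, since $G$ has finite abelianization.

\smallskip
For a multicurve $\sigma$, let $r(\sigma)$ be the rank of the image of $\Tw(\sigma)$ in $Q$, and let
$Q_\sigma$ be the image of $\Gamma_\sigma$ in $Q$.

\Para{Claim 2}
If $P$ is a pants decomposition, then $r(P)=q$. If $r(\sigma)=q$, then the image of $\Tw(\sigma)$
is a central subgroup of finite index in $Q_\sigma$.

\Para{Proof of Claim}
Given any $\sigma$, choose $A\subset\Tw(\sigma)$ of rank $r(\sigma)$ with $A\cap N=1$. The group
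$N\rtimes A\subset\Gamma$ is of type $\FP$, and it has dimension $n+r(\sigma)$ by Lemma
\ref{lemma:dimension}(a). Hence $r(\sigma)\leq q$. For a pants decomposition, $N\cap\Tw(P)$ has rank at
most $\cd N=n$, so $r(P)\geq q$.

The group $\Gamma_\sigma$ is finitely generated. It fixes each curve of $\sigma$, since distinct
disjoint curves partition the punctures differently. It therefore centralizes $\Tw(\sigma)$, so
$N\rtimes A$ is normal in $N\Gamma_\sigma$. If $r(\sigma)=q$, then $N\rtimes A$ has dimension
$m-3\geq\cd(N\Gamma_\sigma)$. By Lemma \ref{lemma:dimension}(b), it has finite index in $N\Gamma_\sigma$.

\smallskip
Arrange the punctures $1,\ldots,m$ along a line. Let $[a,b]$ be the round curve enclosing the
punctures $a,\ldots,b$, and let $t_{[a,b]}\in Q$ be the image of the twist about it. We set
$t_{[a,a]}=1$. All curves enclosing $j$ punctures lie in one $G$-orbit. Call $j\in\{2,\ldots,m-2\}$ a
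{\em torsion size} if the twists about these curves have finite order in $Q$. Then $j$ is a torsion
size if and only if $m-j$ is. Let $P_0$ be the pants decomposition $\{[1,j] : 2\leq j\leq m-2\}$.

\Para{Claim 3}
There is a torsion size.

\Para{Proof of Claim}
Since $r(P_0)=q<|P_0|$, there is a relation
$$t_{[1,j]}^{e_j}=\prod_{i\neq j}t_{[1,i]}^{e_i}\quad\text{with } e_j\neq 0.$$
The group $G$ is generated by the half twists $s_1,\ldots,s_{m-1}$, and $s_i$ fixes $[1,l]$ whenever
$l\neq i$. The left side of the relation thus commutes with $s_i$ for $i\neq j$, and the right side
commutes with $s_j$. So $t_{[1,j]}^{e_j}$ is central, and Claim 1 applies.

\Para{Claim 4}
If $j$ is a torsion size and $j+1\leq m-2$, then $j+1$ is a torsion size.

\Para{Proof of Claim}
Set $l=j+1$. For $1\leq a\leq l-1$, define
$$z_a=t_{[1,a]}\;t_{[a+1,l]}^{-1}\;t_{[1,l]}^{\,l-1-a}.$$
The three factors commute. We show by descending induction on $a$ that $z_a$ has finite order. This
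holds for $z_{l-1}=t_{[1,j]}$. Assume that it holds for $z_{a+1}$, where $1\leq a\leq l-2$, and
consider the multicurve
$$\sigma=\{[1,i] : 2\leq i\leq a\}\cup\{[i,l] : a+2\leq i\leq l-1\}\cup\{[1,i] : l\leq i\leq m-2\}.$$
Adding $[1,a+1]$ to $\sigma$ gives a pants decomposition. Since $z_{a+1}$ has finite order, a
nontrivial power of $t_{[1,a+1]}$ lies in the image of $\Tw(\sigma)$. Hence $r(\sigma)=q$, and by
Claim 2 the center of $Q_\sigma$ has finite index. By Schur's theorem \cite{Ro}, the commutator
subgroup of $Q_\sigma$ is finite. The elements of finite order in $Q_\sigma$ therefore form a normal
subgroup, and the quotient $\overline{Q}_\sigma$ by it is abelian.

One piece of $\sigma$ is a four-holed sphere whose holes are $[1,a]$, the puncture $a+1$,
$[a+2,l]$, and $[1,l]$. The lantern relation in this piece involves the interior curves $[1,a+1]$
and $[a+1,l]$, together with a third curve that encloses $l-1=j$ punctures. The twist about the
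third curve has finite order in $Q$. So in $\overline{Q}_\sigma$ the lantern relation reads
$$t_{[1,a]}\,t_{[a+2,l]}\,t_{[1,l]}=t_{[1,a+1]}\,t_{[a+1,l]}.$$
This says exactly that $z_a=z_{a+1}$ in $\overline{Q}_\sigma$. Hence $z_a$ has finite order.

In particular, $z_1=t_{[2,l]}^{-1}t_{[1,l]}^{\,l-2}$ has finite order. The curve $[2,l]$ encloses $j$
punctures, and $l-2\geq 1$. It follows that $t_{[1,l]}$ has finite order.

\smallskip
By Claims 3 and 4 and the symmetry $j\leftrightarrow m-j$, every size is a torsion size. Thus
$q=r(P_0)=0$. Claim 2 with $\sigma=\emptyset$ now shows that $\Gamma/N$ is finite, a contradiction.
\end{proof}

\section{Descending to a hyperelliptic involution}\label{section:descent}
In this section, $N\neq 1$ is a normal subgroup of $\Mod(\Sigma_g)$ of type $\FP$ that acts trivially
on $H_1(\Sigma_g;\Z/3)$. In particular, $N$ is torsion-free. We prove the following.

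\begin{proposition}\label{proposition:descent}
There is a hyperelliptic involution $\iota$ with $N\cap C(\iota)\neq 1$.
\end{proposition}

\noindent
The proposition follows from the next two lemmas by induction on $s(\tau)$.

\begin{lemma}\label{lemma:start}
There is an involution $\tau$ with $N\cap C(\tau)\neq 1$.
\end{lemma}
\begin{proof}
Let $W$ be a surface of genus $\lfloor g/2\rfloor$ with one boundary circle if $g$ is even and two if
$g$ is odd. Form $\Sigma_g$ by gluing two copies of $W$, using a reflection on each boundary circle.
Interchanging the copies gives an involution $\tau$. Let $\sigma$ be the multicurve along which we
glued, so $\tau$ preserves each curve of $\sigma$. We have
$$\nu(\sigma)=1+2(2g-3)=4g-5\ \text{ for $g$ even},\qquad \nu(\sigma)=2+2(2g-4)=4g-6\ \text{ for $g$ odd}.$$
Proposition \ref{proposition:meet} therefore gives an element $f\in N$. In case (i), $f$ commutes with
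$\tau$. In case (ii), $f$ and $\tau f\tau^{-1}$ are supported in different copies of $W$. Their
product is then a nontrivial element of $N$ that commutes with $\tau$.
\end{proof}

\begin{lemma}\label{lemma:step}
Let $\tau$ be an involution with $N\cap C(\tau)\neq 1$ and $s(\tau)\geq 1$. There is then an involution
$\tau'$ with $N\cap C(\tau')\neq 1$ and $s(\tau')<s(\tau)$.
\end{lemma}
\begin{proof}
Write $s=s(\tau)$ and $S=S_\tau$, so $S$ has $m\geq 2$ punctures and $\nu(S)=4s-4+m$. Let
$p\colon\Sigma_g\to\Sigma_g/\tau$ be the projection, and let $\epsilon\colon H_1(S)\to\Z/2$ classify
the double cover of $S$. It takes the value $1$ on a loop around any puncture.

Since $N$ is torsion-free, $N\cap C(\tau)$ embeds in $\Mod(S)$. By Theorem \ref{theorem:bh}, the image of
$C(\tau)$ contains a neat subgroup $\Gamma$. Let $N'$ be the intersection of $\Gamma$ with the image of
$N\cap C(\tau)$. Then $N'$ is a nontrivial normal subgroup of $\Gamma$, and it is of type $\FP$ by Lemma
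\ref{lemma:smith}.

{\em Cutting.} Choose $s$ disjoint pairs of curves $a_i,b_i$ in $S$, where $a_i$ meets $b_i$ once. If
$\epsilon(a_i)=0$, replace $a_i$ by its band sum with a loop around a puncture, along an arc that misses
the other curves. We can thus assume that $\epsilon(a_i)=1$ for all $i$. Let $Y_1$ be a regular neighborhood of
$a_1\cup b_1$. If $s\geq 2$, let $Y_2$ be a disjoint subsurface of genus $s-1$ that contains the other
pairs, has one boundary circle, and contains no punctures. Let $R$ be the closure of the complement
of the $Y_i$. It is planar and contains all the punctures. Each $p^{-1}(Y_i)$ is connected and has two
boundary circles. Set
$$\sigma=\{\partial Y_1,\partial Y_2\}\ \text{ if } s\geq 2,\qquad \sigma=\{a_1,\partial Y_1\}\ \text{ if } s=1.$$
In the first case,
$$\nu(\sigma)=2+1+(4s-7)+(m-1)=\nu(S)-1.$$
In the second case, $\nu(\sigma)=2+0+(m-2)=\nu(S)$. Proposition \ref{proposition:meet} therefore
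gives a nontrivial $f\in N'$ that is a product of even powers of twists. If $s\geq 2$, the curves
involved all lie in a single one of $Y_1$, $Y_2$, and $R$; here we count $\partial Y_1$ and
$\partial Y_2$ as lying in $R$. If $s=1$, each curve involved equals $a_1$ or lies in $R$.

{\em Lifting.} An even power of a twist $T_b$ lifts to a power of the product of the twists about
the components of $p^{-1}(b)$. Let $\hat f\in C(\tau)$ be the resulting lift of $f$. Either $\hat f$
or $\tau\hat f$ lies in $N$, so $\hat f^2\in N$. This element is nontrivial because $f$ has infinite
order. Moreover, $\hat f$ commutes with every involution that preserves $p^{-1}(b)$ for each curve $b$
involved in $f$.

{\em Pasting.} Suppose that $s\geq 2$, and let $W\in\{Y_1,Y_2,R\}$ contain the curves involved in $f$.
Each complementary component of $W$ in $\Sigma_g/\tau$ has one boundary circle, and its preimage is
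connected with two boundary circles. Lemma \ref{lemma:paste} from the appendix gives an involution
$\tau'$ that agrees with $\tau$ on $p^{-1}(W)$, with $s(\tau')$ equal to the genus of $W$. This genus is
less than $s$, and $\hat f^2\in N\cap C(\tau')$.

Suppose that $s=1$. Since $\epsilon(a_1)=1$, the preimage $p^{-1}(a_1)$ is a single curve. It does not
separate $p^{-1}(Y_1)$, because $\epsilon$ is nonzero on the pair of pants $Y_1\setminus a_1$. Lemma
\ref{lemma:paste} with $W=R$ gives a hyperelliptic involution $\tau'$ that agrees with $\tau$ on
$p^{-1}(R)$ and preserves $p^{-1}(a_1)$. Again $\hat f^2\in N\cap C(\tau')$.
\end{proof}

\section{Normal subgroups that contain powers of twists}\label{section:twist}

\subsection{The proof of Theorem \ref{theorem:twist}}
The idea is that $N$ contains many tori of dimension $3g-3$, and each is detected by a locus of real
curves in Teichm\"uller space. If $N$ is of finite type, these loci fall into finitely many $N$-orbits.

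\begin{proof}[Proof of Theorem \ref{theorem:twist}]
Passing to a finite-index subgroup of $N$ that is still normal in $\Mod(\Sigma_g)$, we can assume that
$N$ is torsion-free. Fix $e>0$ such that $T_c^e\in N$ for every nonseparating curve $c$. Set $r=3g-3$.

Write $\Sigma_g$ as the double of a sphere $U$ with $g+1$ boundary circles, and let $\rho$ be the
orientation-reversing reflection that interchanges the two halves. Cut $U$ into hexagons along $r$
arcs, each joining two different boundary circles. Such arcs come from any triangulation of the sphere
with $g+1$ vertices and no loop edges. The doubles of the arcs form a pants decomposition $P$. Each
curve of $P$ meets some circle of $\partial U$ once, and each circle of $\partial U$ meets some curve of
$P$ once. All these curves are therefore nonseparating.

Use Fenchel--Nielsen coordinates $(\ell,\theta)\in\R_{>0}^r\times\R^r$ for $P$, with $\partial U$ as the
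seams. Normalize them so that $T_c$ adds $1$ to $\theta_c$. Then $\rho$ acts by
$(\ell,\theta)\mapsto(\ell,-\theta)$, and its fixed set is $X_\rho=\{\theta=0\}$.

Let $\mathcal{R}$ be the set of conjugates of $\rho$ by elements of $\Mod(\Sigma_g)$. For
$\rho'\in\mathcal{R}$, the fixed set $X_{\rho'}\subset\Teich_g$ is a closed submanifold of codimension
$r$. The extended mapping class group acts properly, so a compact set meets only finitely many of the
$X_{\rho'}$. To a singular $r$-simplex $\Delta$ in $\Teich_g$ that is transverse to this family, assign
$$u(\Delta)=\sum_{\rho'\in\mathcal{R}}\#\big(\Delta^{-1}(X_{\rho'})\big)\,\rho'\ \in\ k[\mathcal{R}].$$
This is an $N$-equivariant cocycle. Since $N$ acts freely on the contractible manifold $\Teich_g$, we
obtain a class $u\in H^r(N;k[\mathcal{R}])$. For an $N$-orbit $O\subset\mathcal{R}$, let
$u_O\in H^r(N;k[O])$ be the corresponding component of $u$.

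\Para{Claim}
Every $u_O$ is nonzero.

\Para{Proof of Claim}
Conjugating by $\Mod(\Sigma_g)$, we can assume that $\rho\in O$. The group
$A=\langle T_c^e : c\in P\rangle\cong\Z^r$ lies in $N$. Restrict $u_O$ to $A$, and apply the $A$-module
map $k[O]\to k$ that is $1$ on the $A$-orbit of $\rho$ and $0$ on the rest of $O$. The resulting class in
$H^r(A;k)$ counts intersections with the disjoint submanifolds $\{\theta=v\}$ for $v\in e\Z^r$. The
fundamental class of $A$ is carried by the torus $(\{\ell_0\}\times\R^r)/e\Z^r$. This torus has exactly
one such intersection, and it is transverse. So the class is nonzero.

\smallskip
Since $N$ is of type $\FP_r$, the class $u$ is represented by a homomorphism from a finitely generated
module to $k[\mathcal{R}]$. Hence $u_O=0$ for all but finitely many $O$. By the claim, $N$ has only
finitely many orbits on $\mathcal{R}$. Equivalently, the centralizer $C$ of $\rho$ in $\Mod(\Sigma_g)$ has
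finite-index image in $Q=\Mod(\Sigma_g)/N$.

At each point of $X_\rho$, the isometry representing $\rho$ has the geodesic representative of
$\partial U$ as its fixed set. Since $C$ preserves $X_\rho$, it preserves the multicurve $\partial U$. So if
$a$ is a circle of $\partial U$, a finite-index subgroup of $C$ commutes with $T_a$. The image of $T_a$ in
$Q$ therefore has finitely many conjugates. These conjugates have finite order, and they generate $Q$
because twists about nonseparating curves generate $\Mod(\Sigma_g)$. By Dietzmann's lemma \cite{Ro}, a
finite conjugation-invariant set of elements of finite order generates a finite group. Thus $Q$ is finite.
\end{proof}

\subsection{The proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{theorem:main}]
Assume that $N$ is infinite. Replace it by its intersection with the kernel of the action on
$H_1(\Sigma_g;\Z/3)$. Then $N$ is nontrivial and torsion-free, and $\cd N\leq 4g-5$ by Theorem
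\ref{theorem:harer}. Since $N$ is of type $\FP_{4g-5}$, it is of type $\FP$.

By Proposition \ref{proposition:descent}, there is a hyperelliptic involution $\iota$ with
$N\cap C(\iota)\neq 1$. By Theorem \ref{theorem:bh} and Lemma \ref{lemma:smith}, the group
$N\cap C(\iota)$ maps isomorphically onto an infinite normal subgroup of $\Mod(S_0^{2g+2})$ of type $\FP$.
This subgroup has finite index by Theorem \ref{theorem:sphere}, so it contains the $e$th power of a half
twist for some $e>0$. A half twist lifts to a Dehn twist $T_a$ about a nonseparating curve. Hence $T_a^e$
or $\iota T_a^e$ lies in $N$, and in either case $T_a^{2e}\in N$. By Theorem \ref{theorem:twist}, $N$ has
finite index.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{corollary:covers} and \ref{corollary:torelli}]
In Corollary \ref{corollary:covers}, the manifold $\Teich_g/N$ is a classifying space for the infinite
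group $N$, so the theorem applies directly. For Corollary \ref{corollary:torelli}, the groups
$\Torelli(\Sigma_g)$ and $\mathcal{K}(\Sigma_g)$ are torsion-free and have infinite index. Their integral
cohomological dimensions are $3g-5$ and $2g-3$ \cite{BBM}. If $N$ had the stated finiteness property, it
would therefore be of type $\FP$, contrary to Theorem \ref{theorem:main}.
\end{proof}

\appendix
\section{Appendix on free groups and involutions}

\subsection{Abelian groups of outer automorphisms}
We use two known facts about a free group $B$ of finite rank at least $2$. First, a finitely generated
subgroup of $\Out(B)$ either contains a fully irreducible element or has a finite-index subgroup that
fixes the conjugacy class of a nontrivial proper free factor \cite{HM,Ho}. Second, a fully irreducible
element has virtually cyclic centralizer \cite{BFH}.

\begin{lemma}\label{lemma:out}
Let $F\neq 1$ be a finitely generated free group, let $A\cong\Z^2$, and let $A\to\Out(F)$ be a
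homomorphism. Then some nontrivial element of $A$ fixes the conjugacy class of a nontrivial element
of $F$.
\end{lemma}
\begin{proof}
Among the nontrivial free factors of $F$ whose conjugacy classes have finite $A$-orbit, choose one $B$ of
least rank. Possibly $B=F$. Let $A'\cong\Z^2$ be the stabilizer of its conjugacy class. Since $B$ is its
own normalizer, restriction defines a homomorphism $A'\to\Out(B)$.

If $B$ has rank $1$, the image is finite. Otherwise, the minimality of $B$ and the first fact show that
the image contains a fully irreducible element. The image is abelian, so it is virtually cyclic by the
second fact. In both cases the kernel is nontrivial. Its elements fix the conjugacy class of every
element of $B$.
\end{proof}

\subsection{Pasting in a hyperelliptic involution}
\begin{lemma}\label{lemma:paste}
Let $\tau$ be an involution of $\Sigma_g$ with projection $p\colon\Sigma_g\to\Sigma_g/\tau$. Let $W$ be a
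compact connected proper subsurface of $\Sigma_g/\tau$ whose boundary misses the branch points. Assume
that each complementary component $Z$ of $W$ has one boundary circle, and that $p^{-1}(Z)$ is connected
with two boundary circles. Then there is an involution $\tau'$ that agrees with $\tau$ on $p^{-1}(W)$,
with $s(\tau')$ equal to the genus of $W$. Given a simple closed curve in some $p^{-1}(Z)$ that does not
separate $p^{-1}(Z)$, we can also arrange that $\tau'$ preserves it.
\end{lemma}
\begin{proof}
A connected surface of genus $h$ with two boundary circles is a double cover of a disc, branched over
$2h+2$ points. Its deck transformation interchanges the two boundary circles. If $h\geq 1$, the deck
transformation preserves a nonseparating curve, namely the preimage of an arc joining two branch
points. By the classification of surfaces, we can take this to be any given nonseparating curve.

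Choose such a deck transformation on each $p^{-1}(Z)$. Both it and $\tau$ interchange the two boundary
circles and respect their orientations. After conjugating it by a homeomorphism supported in a collar of
one circle, we can assume that the two maps agree on the boundary. Gluing these maps to
$\tau|_{p^{-1}(W)}$ gives an involution $\tau'$. Its quotient is $W$ with a disc attached to each
boundary circle.
\end{proof}

\end{document}
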